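\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Faster Deterministic Algorithms for Restricted Shortest Paths\\ with One-Sided Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the restricted shortest paths problem each edge of a directed graph with $n$ vertices and $m$ edges has a weight and a cost, and we seek a lightest path whose cost is within a budget. Approximation schemes that err in only one of the two criteria have taken about $mn$ time since 2001. The faster algorithms found since then for general graphs err in both.

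We give deterministic algorithms that match the optimal weight exactly and exceed the budget by a factor of at most $1+\eps$. For integer weights at most $W$ the time is $O((m+n\log n)\,\eps^{-2}\log(nW))$. For arbitrary non-negative real weights it is $\Ot(\min\{n^2/\eps^2,(mn)^{4/5}/\eps^3\})$. Exchanging the two criteria gives a fully polynomial-time approximation scheme (FPTAS) that respects the budget exactly and runs in near-linear time for integer costs and fixed $\eps$.
\end{abstract}

\section{Introduction}

Finding a shortest path subject to a budget is a basic problem in routing and scheduling. In the \emph{restricted shortest paths} problem (RSP) each edge $e$ of a graph $G=(V,E)$ has a weight $w(e)\ge0$ and a cost $c(e)\ge0$. Given a source $s$ and a budget $C$, we want a lightest path of cost at most $C$ from $s$ to each target. The problem is NP-hard~\cite{GJ79}. An \emph{$(\alpha,\beta)$-approximation} is a path of weight at most $\alpha$ times the optimum and cost at most $\beta C$.

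The classical approximation schemes~\cite{War87,Has92,LR01,GRKL01} have \emph{one-sided} error: either $\alpha=1$ or $\beta=1$. The best of them take $\Ot(mn/\eps)$ time. Faster algorithms were given by Bernstein~\cite{Ber12} for undirected graphs and by Ashvinkumar, Bernstein and Karczmarz~\cite{ABK25} for directed graphs, and Ashvinkumar~\cite{Ash26} recently reached near-linear time. These are $(1+\eps,1+\eps)$-approximations, so the path returned may be both infeasible and heavier than the optimum. To our knowledge no one-sided scheme polynomially faster than $mn$ was known for general graphs, even for undirected graphs and constant $\eps$.

\subsection{Our Results}

We show that one-sided error can be achieved in near-linear time for integer weights, and well below $mn$ time for real weights. Our algorithms are deterministic and apply to directed and undirected graphs.

\begin{definition}
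Let $d(t,b)$ be the least weight of an $s$--$t$ path of cost at most $b$, or $\infty$ if there is none. Given $0<\eps\le1$, \emph{one-sided RSP} asks for values $\hat d(t)$, $t\in V$, with
\[ d(t,(1+\eps)C)\ \le\ \hat d(t)\ \le\ d(t,C). \]
For one designated target $t$ with $\hat d(t)<\infty$, it also asks for a path of weight at most $\hat d(t)$ and cost at most $(1+\eps)C$.
\end{definition}

The bounds to improve are the following.

\begin{theorem}[\cite{GRKL01,LR01}]\label{thm:old}
One-sided RSP can be solved in $\Ot(mn/\eps)$ time. A $(1+\eps,1)$-approximation for one target can be found in $\Ot(mn/\eps)$ time.
\end{theorem}

\noindent{\bf 1. A Faster Algorithm for Real Weights.}
Our algorithm shares some features with the distributed shortest path algorithm of Agarwal and Ramachandran~\cite{AR18}. They obtain well-behaved $h$-hop paths by computing with $2h$ hops. The spare hops allow a subpath to be exchanged for any other that is no heavier, so structure is paid for in hops and never in weight. They then hit the resulting paths with a blocker set. Their searches are ordered by a key that adds a multiple of the weight to the hop count. We make similar exchanges with arbitrary costs in place of hops, and use a key of the same form to find them. For bound (ii) below we follow them in using blocker sets.

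\begin{theorem}\label{thm:real}
For non-negative real weights and costs, one-sided RSP can be solved deterministically in\\
(i) $\Ot(n^2/\eps^2)$ time, and in\\
(ii) $\Ot((mn)^{4/5}/\eps^3)$ time.
\end{theorem}

Neither bound depends on the magnitudes of the numbers.

\medskip\noindent{\bf 2. Near-Linear Time for Integer Weights.}
For integer weights the spare budget can be used in a simpler way.

\begin{theorem}\label{thm:int}
Let the weights be integers in $[0,W]$, where $W\ge 1$, let the costs be non-negative reals, and let $L=\lceil\ln(8nW)\rceil$. One-sided RSP can be solved deterministically in time
\[ O\Big((m+n\log n)\cdot\min\big\{L/\eps^2,\ \sqrt{nL}/\eps\big\}\Big). \]
\end{theorem}

For polynomially bounded weights the first bound is near-linear when $\eps$ is fixed. The second improves Theorem~\ref{thm:old} by a factor of $\sqrt n$, up to logarithms, for every $\eps$.

\medskip\noindent{\bf 3. A Faster FPTAS.}
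Both algorithms can be made to respect the budget exactly.

\begin{theorem}\label{thm:fptas}
Given a target $t$ with $d(t,C)<\infty$, a path of cost at most $C$ and weight at most $(1+\eps)d(t,C)$ can be found deterministically in\\
(i) $\Ot(m\cdot\min\{L/\eps^2,\sqrt{nL}/\eps\})$ time for integer costs, where $L=\log(n(C+2))$, and in\\
(ii) $\Ot(\min\{n^2/\eps^2,(mn)^{4/5}/\eps^3\})$ time for real costs.
\end{theorem}

\noindent{\bf Roadmap.} Sections~\ref{sec:model} and~\ref{sec:related} cover conventions and earlier work. Section~\ref{sec:real} proves Theorem~\ref{thm:real}. Section~\ref{sec:int}, which can be read first, proves Theorem~\ref{thm:int}. Section~\ref{sec:add} gives the FPTAS and a consequence for hop-bounded paths, and Section~\ref{sec:concl} lists what remains open. Table~\ref{tab} compares the bounds.

\begin{table}[t]
\centering\footnotesize
\caption{Approximation schemes for RSP with constant $\eps$. Logarithms of the aspect ratio are omitted for earlier work. The $(1+\eps,1)$ bounds are for one target.}\label{tab}
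\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|}
\hline
Author & (Weight, cost) & Instances & Rand./Det. & Time\\ \hline
Goel et al.~\cite{GRKL01} & $(1,1+\eps)$ & directed & Det. & $\Ot(mn)$\\
Lorenz, Raz~\cite{LR01} & $(1+\eps,1)$ & directed & Det. & $\Ot(mn)$\\
Ashvinkumar et al.~\cite{ABK25} & $(1,1+\eps)$ & acyclic & Det. & $\Ot(n^2)$\\ \hline
Bernstein~\cite{Ber12} & $(1+\eps,1+\eps)$ & undirected & Rand. & $mn^{o(1)}$\\
Ashvinkumar et al.~\cite{ABK25} & $(1+\eps,1+\eps)$ & directed & Rand. & $\Ot(\min\{n^2,(mn)^{4/5}\})$\\
Ashvinkumar~\cite{Ash26} & $(1+\eps,1+\eps)$ & directed & Det. & near-linear\\ \hline
{\bf This paper} & $(1,1+\eps)$ & integer weights & Det. & $\Ot(m\log(nW))$\\
{\bf This paper} & $(1+\eps,1)$ & integer costs & Det. & $\Ot(m\log(nC))$\\
{\bf This paper} & either one & real numbers & Det. & $\Ot(\min\{n^2,(mn)^{4/5}\})$\\ \hline
\end{tabular}
\end{table}

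\subsection{Model and Conventions}\label{sec:model}

We count arithmetic operations and comparisons, and $\Ot$ hides powers of $\log(n/\eps)$. Section~\ref{sec:real} rounds only numbers bounded by $\mathrm{poly}(n/\eps)$, which a real RAM can do by binary search. In Section~\ref{sec:int} rounding takes unit time, as on a word RAM.

The graph is simple and directed, with $n\ge2$ and $m\ge n-1$. The case $C=0$ is ordinary shortest paths, so for one-sided RSP we scale to $C=1$ and ignore edges of cost above $1$. Paths are simple; walks need not be. A walk $P'$ \emph{$\alpha$-replaces} $P$ if it has the same ends, $w(P')\le w(P)$ and $c(P')\le\alpha\,c(P)$.

A \emph{derived edge} stands for a non-empty walk of $G$ with distinct ends, and has that walk's weight and cost. It is stored by pointers to the parts from which it was built. To turn an $s$--$t$ walk with derived edges into a path, traverse these pointers, visiting each record once, and take any $s$--$t$ path among the edges of $G$ reached. This raises neither weight nor cost, and takes no longer than building the records did.

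\subsection{Related Work}\label{sec:related}

\noindent{\bf Restricted shortest paths.}
The closest work to Section~\ref{sec:real} is~\cite{ABK25}. From it we take the dynamic program that inspects each edge at its own frequency, the use of a vertex order to set the frequencies, and the plan of adding shortcuts inside blocks for sparse graphs. Its authors describe error in both criteria as inherent to their approach on general graphs. Our new step is a vertex order that loses no weight and serves all weight scales at once (Lemma~\ref{lem:layout}). The guarantee announced in~\cite{Ash26} is also two-sided; we compare with that guarantee and make no claim about how the methods relate.

\smallskip\noindent{\bf Blocker sets and decompositions.}
Blocker sets come from~\cite{King99,ARKP18,AR18}. Building each from the previous one follows Karczmarz and Sankowski~\cite{KS21}. Deterministic decompositions of directed graphs into slightly overlapping balls appear in~\cite{HJS25,Li25}. Lemma~\ref{lem:scales} adapts the offline incremental shortest path algorithm of G\'orkiewicz and Karczmarz~\cite{GK25}.

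\smallskip\noindent{\bf Rounding.}
Chan~\cite{Chan18} used randomized rounding to save a factor of $\sqrt n$ for knapsack. The recurrence in Section~\ref{sec:int} is a Markov chain approximation of the kind used in optimal control~\cite{KD01}. We solve it by a generalization of Dijkstra's algorithm in the spirit of~\cite{Knu77}, and recover a path with a pessimistic estimator~\cite{Rag88}.

\section{Faster Algorithm for Real Weights Using a Blocker Set}\label{sec:real}

The algorithm has three parts. We state them, prove Theorem~\ref{thm:real}, and then supply the two constructions. The first part is a version of the dynamic program of~\cite{ABK25}.

\begin{lemma}\label{lem:dp}
Let each edge $e$ of an $n$-vertex multigraph have a positive integer \emph{period} $\pi(e)$. Let $b>0$, $\Lambda\ge1$ and $0<\delta\le1$. In time $O(|E|+(\Lambda/\delta)(n+\sum_e1/\pi(e)))$ we can find, for each $t$, a walk from $s$ of cost at most $(1+\delta)b$ that is no heavier than any $s$--$t$ walk of cost at most $b$ and total period at most $\Lambda$. (If no walk of the latter kind exists, we may return none.) Each walk found has $O(\Lambda/\delta)$ edges.
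\end{lemma}
\begin{proof}
Let $\mu=\delta b/\Lambda$. Consider a traveller who starts at $s$ at time $0$ and may wait freely. The traveller may enter $e$ only at a multiple of $\pi(e)$, and needs $\lfloor c(e)/\mu\rfloor+1$ steps to cross it. A walk completed by time $(1+\delta)b/\mu$ has cost at most $(1+\delta)b$. A walk of cost at most $b$ and total period at most $\Lambda$ can be completed by time $b/\mu+\Lambda=(1+\delta)b/\mu$. So it suffices to compute lightest paths in the time-expanded graph, which is acyclic and has the stated size.
\end{proof}

The second part plays the role of a topological order. Let $\lambda=\lceil\log_2n\rceil$.

\begin{definition}[{\bf Layout}]
A \emph{layout} of $G$ is a sequence $\sigma$ of at most $8n$ vertices in which every vertex occurs, together with a set $H_i$ of at most $2\lambda$ derived edges, called \emph{shortcuts}, for each position $i$. Let $G^+$ be $G$ with all shortcuts added.

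A \emph{placement} of a walk $v_0,\dots,v_r$ of $G^+$ is a sequence of positions $i_0,\dots,i_r$ with $\sigma(i_a)=v_a$, such that if the $a$-th edge is a shortcut then it lies in $H_{i_{a-1}}\cup H_{i_a}$. Its \emph{movement} is $\sum_a|i_a-i_{a-1}|$.
\end{definition}

\begin{lemma}\label{lem:layout}
Let $G$ have maximum degree $\Delta$. In $\Ot(n\Delta)$ time we can compute a layout with the following property. For every path $P$ of $G$ with $c(P)\le2$ there is a walk $P'$ of $G^+$ with the same ends, $w(P')\le w(P)$ and $c(P')\le c(P)+\eps$, that has a placement of movement at most $\Lambda=O(n\lambda^5/\eps)$.
\end{lemma}

The third part reduces the number of hops. Its proof uses blocker sets.

\begin{lemma}\label{lem:bridge}
Let $\eps\le1/2$. Let $H$ be a multigraph with at most $n_H\le n$ vertices and at most $m_H$ edges, where $m_H\ge n_H$ and all costs are at least $\eps/n$. Let $1\le h\le n_H$. In time $\Ot((n_Hm_H+(n_H/h)^3)/\eps^2)$ we can compute $\Ot((n_H/h)^2/\eps)$ derived edges, called \emph{bridges}, such that every walk of $H$ of cost at most $2$ is $(1+\eps)$-replaced by a walk with $O(h)$ edges of $H$ and at most one bridge.
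\end{lemma}

\begin{algorithm}[ht]
\caption{One-sided RSP for real weights}\label{alg:real}
\begin{algorithmic}[1]
\State Split vertices so that the maximum degree is $\Delta=O(m/n)$. Raise every cost to at least $\eps/n$.
\State Compute a layout (Section~\ref{sec:layout}).
\State {\bf For bound (i):} give each edge $(u,v)$ of $G$ a period equal to the least distance between a position of $u$ and a position of $v$. Give shortcuts period $1$.
\State {\bf For bound (ii):} compute bridges with parameter $h$ for each block of positions $(aB,(a+3)B]$, $a\ge-1$ (Section~\ref{sec:blocker}). Give bridges period $h$ and edges of $G^+$ period $1$.
\State Apply Lemma~\ref{lem:dp} with $b=(1+\eps)(1+2\eps)$ and $\delta=\eps$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Assume $\eps\le1/2$. The walks returned by Algorithm~\ref{alg:real} have cost $1+O(\eps)$, which suffices after rescaling $\eps$. We must bound their weights and the running time.

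In Step 1 a vertex of degree $k$ becomes $\lceil k/\lceil m/n\rceil\rceil$ copies that share out its edges and are joined in a directed cycle of zero weight and cost. This changes $n$ and $m$ by constant factors, and we keep the same letters. After the costs are raised, an optimal path $P$ has cost at most $1+\eps$. Lemma~\ref{lem:layout} gives a walk $P'$ with $w(P')\le w(P)$, cost at most $1+2\eps$ and movement at most $\Lambda$.

(i) The total period of $P'$ is at most its movement. Also
\[ \sum_e 1/\pi(e)\le16n\lambda+\sum_{i\ne j}1/|i-j|=O(n\lambda), \]
where $i,j$ range over positions. So Step 5 finds a walk no heavier than $P$ in $\Ot(n^2/\eps^2)$ time.

(ii) By (i) we may assume $m\le n^{3/2}$. The graph of a block consists of the subgraph of $G$ induced by the vertices at its positions, and the shortcuts of those positions with their ends. It has $\Ot(B)$ vertices and $\Ot(B\Delta)$ edges. There are $O(n/B)$ blocks. Step 4 therefore takes $\Ot((mB+nB^2/h^3)/\eps^2)$ time and creates $\Ot(nB/(h^2\eps))$ bridges.

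Cut $P'$ greedily into maximal segments of movement at most $B$, separated by single edges. There are at most $\Lambda/B+1$ segments, and each lies in the graph of one block. Apply Lemma~\ref{lem:bridge} to each. The resulting walk is no heavier than $P$, has cost at most $b$, and has total period $\Ot(nh/(B\eps))$. With this period bound, Step 5 takes $\Ot((mnh/B+n^2/h^2)/\eps^3)$ time.

Put $T=(mn)^{4/5}$, $h=\lceil n/\sqrt T\rceil$ and $B=\lceil T/m\rceil$. Then $h\le B\le n$, and each of $mB$, $nB^2/h^3$, $mnh/B$ and $n^2/h^2$ is $O(T)$.
\end{proof}

\subsection{Computing a Layout}\label{sec:layout}

We split $V$ recursively into slightly overlapping sets. Let $R=\lambda^2$ and $A=4R+2$. Fix a set $U\subseteq V$ of size $z\ge2$, and give it the cost allowance $\beta=\eps z/(8n\lambda)$.

Let $0=\theta_1<\dots<\theta_f=\infty$ be the distinct values among $0$, $\infty$ and the numbers $2^iw(e)$, for $e$ in $G[U]$ and $0\le i\le\lambda$. Put $\theta_{f+1}=\infty$. For $1\le k\le f$ the \emph{key} of an edge at \emph{scale} $k$ is
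\[ \kappa_k(e)=A\cdot\big(w(e)/\theta_k+c(e)/\beta\big). \]
Here $0/0=0$, $x/0=\infty$ for $x>0$, and $x/\infty=0$. Put $\kappa_0(e)=\infty$. Keys do not increase with $k$. We write $d_k$ for distance in $G[U]$ under $\kappa_k$.

We use two facts about keys.
\begin{itemize}
\item[(K1)] If $k\ge1$, a walk of $\kappa_k$-key at most $A$ has weight at most $\theta_k$ and cost at most $\beta$.
\item[(K2)] If $F$ is a set of at most $z$ edges of $G[U]$ and $w(F)<\theta_{k+1}$, then $\kappa_k(F)\le A(2+c(F)/\beta)$.
\end{itemize}
(K1) is immediate. In (K2) the case $k=0$ cannot occur, and the case $w(F)=0$ is clear. Otherwise let $e$ be heaviest in $F$, and choose $i$ with $2^iw(e)\le w(F)<2^{i+1}w(e)$. Then $0\le i\le\lambda$, so $2^iw(e)$ is one of the listed values, and it is below $\theta_{k+1}$. Hence $w(F)<2\theta_k$.

We first find the scale at which each vertex comes close to a given vertex.

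\begin{lemma}\label{lem:scales}
Given $p\in U$, in $\Ot(z\Delta)$ time we can find for every $v\in U$ an index $k(v)\in\{0,\dots,f\}$ such that\\
(a) if $k(v)\ge1$ then $d_{k(v)}(p,v)>2R$, and\\
(b) if $k(v)<f$ then we hold a $p$--$v$ walk of $\kappa_{k(v)+1}$-key at most $2R+1$.
\end{lemma}
\begin{proof}
Let $\tau=2R+2$ and $\xi=1/\lceil\log_2f\rceil$. We define estimates $\phi_1\ge\dots\ge\phi_f$ from $U$ to $[0,\tau]$. Whenever $\phi_k(v)<\tau$ we will hold a $p$--$v$ walk of $\kappa_k$-key at most $\phi_k(v)$.

For $k\in\{1,f\}$ compute $\phi_k(v)=\min\{\tau,d_k(p,v)\}$. Then bisect $[1,f]$ recursively. In an interval $[a,b]$ with midpoint $k$, call $v$ \emph{active} if $\phi_a(v)-\phi_b(v)>\xi$. For inactive $v$ put $\phi_k(v)=\phi_a(v)$. For active $v$ let $\psi(v)$ be the least value of $\phi_a(u)+\kappa_k(S)$ over all $u$--$v$ paths $S$ whose only inactive vertex is $u$, and put
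\[ \phi_k(v)=\max\{\phi_b(v),\ \min\{\phi_a(v),\psi(v)\}\}. \]
This keeps the estimates monotone. The required walk is either the one held for $v$ at scale $a$, or the one held for $u$ followed by $S$.

We claim that $\phi_k(v)\le d_k(p,v)+i\xi$ when $k$ is a midpoint at recursion depth $i\ge1$. For every $v$, induction gives $\phi_b(v)\le d_k(p,v)+(i-1)\xi$. This proves the claim for inactive $v$. For active $v$, take the last inactive vertex on a $\kappa_k$-shortest path from $p$; there is one, since $p$ is inactive. It shows that $\psi(v)\le d_k(p,v)+i\xi$, and the claim follows. Thus $\phi_k(v)\le d_k(p,v)+1$ for all $k$. Let $k(v)$ be the largest $k$ with $\phi_k(v)>2R+1$, or $0$ if there is none. Then (a) and (b) hold.

A vertex inactive in an interval stays inactive in all its subintervals, with the same left value. So we keep the left values in one array, and each call examines only the vertices active in its parent. The values $\psi$ come from one run of Dijkstra's algorithm on the edges entering active vertices. The index $k(v)+1$ is $1$, $f$, $f+1$, or a midpoint at which $v$ is active, so it can be recorded along the way. By monotonicity, a vertex is active in at most $\tau/\xi$ intervals of each depth. This gives the time bound.
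\end{proof}

The next lemma is one step of the recursion.

\begin{lemma}\label{lem:split}
In $\Ot(z\Delta)$ time we can compute a partition $I_1,\dots,I_q$ of $U$ into non-empty sets, sets $X_1,\dots,X_q$, and scales $k_1\ge\dots\ge k_q\ge0$ with the following properties, where $Y_j=I_j\cup\dots\cup I_q$.
\begin{enumerate}
\item[(a)] $I_j\subseteq X_j\subseteq Y_j$, $|X_j|\le z/2$, and $\sum_j|X_j|\le(1+2/\lambda)z$.
\item[(b)] For each $j$, either every path of $G[Y_j]$ from $I_j$ to $Y_j\setminus X_j$ has $\kappa_{k_j}$-key above $1$, or every path of $G[Y_j]$ from $Y_j\setminus X_j$ to $I_j$ does.
\item[(c)] Unless all $k_j$ equal $f$, there is a \emph{pivot} $p\in U$, and for each vertex we hold at most one walk to $p$ and at most one from $p$. If $k_j<f$ and $u,v\in Y_j$, then the walks $u\to p$ and $p\to v$ exist. Together they have weight at most $\theta_{k_j+1}$ and cost at most $\beta$.
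\end{enumerate}
\end{lemma}
\begin{proof}
To \emph{grow} from $v$ in $G[Y]$ at scale $k$, outward or inward, let $N(r)$ be the ball of radius $r$ in that direction. Take the least integer $r\ge0$ with $|N(r+1)|\le(1+1/\lambda)|N(r)|$, and return $I=N(r)$ and $X=N(r+1)$. Since $(1+1/\lambda)^R\ge n$, we have $r+1\le R$. The pair satisfies (b), and Dijkstra's algorithm finds it in $\Ot(|X|\Delta)$ time.

A \emph{trial} at scale $k$ starts with $Y=U$. While $Y\ne\emptyset$, it picks $v\in Y$ and grows in both directions, settling one vertex in each alternately, until one growth ends. If that growth has $|X|\le z/2$, the trial records $(I,X)$ and removes $I$ from $Y$. Otherwise the trial \emph{fails at $v$}, and both balls of radius $R$ around $v$ have more than $z/2$ vertices. A trial takes $\Ot(z\Delta)$ time.

If the trial at scale $f$ succeeds, return its output. Suppose it fails. The trial at scale $0$ succeeds, with singletons. So binary search finds $k^*$ such that the trial at $k^*$ succeeds and the trial at $k^*+1$ fails, say at $p$. At every scale above $k^*$, both balls of radius $R$ around $p$ in $G[U]$ have more than $z/2$ vertices.

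Apply Lemma~\ref{lem:scales} to $p$ in $G[U]$ and in its reverse. The \emph{rank} of $v$ is the maximum of $k^*$ and the two indices obtained. Suppose $v$ has rank $k>k^*$. Then $d_k(p,v)>2R$ or $d_k(v,p)>2R$. In the first case the inward ball of radius $R$ around $v$ misses the outward ball of radius $R$ around $p$, so it has fewer than $z/2$ vertices. In the second case the same holds for the outward ball around $v$.

Now start with $Y=U$. While $Y$ has a vertex of rank above $k^*$, take one of largest rank $k$. Grow from it in $G[Y]$ at scale $k$ in the direction just found, record $(I,X,k)$, and remove $I$ from $Y$. Let $Y^*$ be what remains. Append the pairs of the trial at $k^*$, intersected with $Y^*$, with scale $k^*$. Omit those whose first set becomes empty.

Intersecting preserves (b). Each of the two stages contributes at most $z/\lambda$ to $\sum_j|X_j\setminus I_j|$, which gives (a). Every vertex of $Y_j$ has rank at most $k_j$. If $k_j<f$, its two walks therefore have $\kappa_{k_j+1}$-key at most $2R+1$ each, and (K1) gives (c).
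\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layout}]
Build an ordered tree with root $V$. A node $U$ with $|U|\ge2$ has the sets $X_1,\dots,X_q$ of Lemma~\ref{lem:split} as children. The leaves are singletons, and reading them in order gives $\sigma$. Let $H_i$ consist of the walks held between $\sigma(i)$ and the pivots, other than $\sigma(i)$ itself, of the ancestors of leaf $i$.

Internal nodes have depth less than $\lambda$. Let $\|U\|$ be the number of leaves below $U$. By (a),
\[ |U|\le\|U\|\le(1+2/\lambda)^{\lambda}|U|<8|U|. \]
So we have a layout. The sets at each depth have total size at most $8n$, and the time is $\Ot(n\Delta)$.

The rest of the proof is analysis only. Given $P$, we maintain a walk with the same ends, made of \emph{pieces} joined by \emph{links}. The pieces are vertex-disjoint subpaths of $P$, and each is owned by a tree node that contains its vertices. A link is an edge of $P$ or a detour through a pivot. At first the root owns $P$. We process the internal nodes in order of depth, skipping those that own nothing. Suppose $U$ owns $g_U$ pieces, of total cost $c_U$, when it is processed.

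\smallskip\noindent\emph{1. The exchange.}
For each $j$, consider the first and last vertices of $U$'s pieces that lie in $Y_j$. Let $F_j$ be the set of edges of $U$'s pieces between these two vertices; it is empty if there are no such vertices.

Suppose some $j$ has $F_j\ne\emptyset$ and $w(F_j)\ge\theta_{k_j+1}$, and take the least such $j$. Then $k_j<f$. Replace everything on the walk between the two vertices by the detour of Lemma~\ref{lem:split}(c). The weight does not increase, and the cost increases by at most $\beta$. Pieces of other nodes are either untouched or removed whole, and $U$ now owns at most $g_U+1$ pieces. If the sets $F_i$ are defined afresh, those with $i\ge j$ are empty and the others have only shrunk.

Whether or not an exchange took place, every $F_j$ is now empty or has weight below $\theta_{k_j+1}$. By (K2),
\begin{equation}\label{eq:window}
\kappa_{k_j}(F_j)\le b_U:=A(2+c_U/\beta)\qquad\text{for all }j.
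\end{equation}

\noindent\emph{2. Passing pieces to the children.}
Let $\mathcal S_1$ be the set of $U$'s pieces. For $j=1,\dots,q$ the members of $\mathcal S_j$ lie in $Y_j$, and we treat each member $S$ as follows. Assume the first case of Lemma~\ref{lem:split}(b); in the second case scan $S$ backward.

Put the maximal prefix of $S$ that avoids $I_j$, if it is non-empty, into $\mathcal S_{j+1}$. If $S$ continues, its next vertex is in $I_j$. Give child $X_j$ the maximal subpath that starts there and stays in $X_j$. If $S$ still continues, call this subpath together with the next edge a \emph{$j$-escape}, and repeat on the rest of $S$. Edges at which we cut become links.

All escapes are edge-disjoint. For $i\le j$, an $i$-escape has $\kappa_{k_j}$-key above $1$, since $k_i\ge k_j$. By~\eqref{eq:window}, at most $b_U$ escapes of index at most $j$ lie in $F_j$.

Two members of $\mathcal S_j$ that come from the same piece of $U$ have an escape of index less than $j$ between them. Indeed, if they come from the same member of $\mathcal S_{j-1}$ then a $(j-1)$-escape separates them, and otherwise induction applies. Such an escape lies in $F_j$, because both members lie in $Y_j$. Every $j$-escape also lies in $F_j$. Finally, $X_j$ receives at most $|\mathcal S_j|$ pieces plus one for each $j$-escape. So both $|\mathcal S_j|$ and the number of pieces given to $X_j$ are at most
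\[ g_U^+:=g_U+1+b_U. \]

\noindent\emph{3. Cost and movement.}
At the end every piece is one vertex owned by a leaf, which gives its position. Place the pivot of a detour made at $U$ at any of its leaves below $U$; if it is an end of the detour, just omit the empty half. This defines $P'$ and its placement. The allowances $\beta$ sum to at most $\eps$ over the tree, so $c(P')\le c(P)+\eps$.

An edge link made at $U$ between children $X_i$ and $X_{i'}$, $i\le i'$, has movement at most $\sum_{j=i}^{i'}\|X_j\|$. If the sum includes the term $j$, the link is attached to an end of a piece given to $X_j$ or to an end of a member of $\mathcal S_j$. There are at most $4g_U^+$ such links. A detour has movement at most $2\|U\|$. So the links made at $U$ have total movement at most $6g_U^+\|U\|$.

Let $\Psi_d=\sum g_U^+\|U\|$, summed over the processed nodes of depth $d$, and let $\Psi_{-1}=8n$. Each child of $U$ owns at most $g_U^+$ pieces. At each depth $\sum\|U\|\le8n$ and $\sum c_U\le2$, and for each node $\|U\|/\beta\le64n\lambda/\eps$. Hence
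\[ \Psi_d\le\Psi_{d-1}+\sum_U(1+b_U)\|U\|\le\Psi_{d-1}+O(n\lambda^3/\eps). \]
The total movement is at most $6\sum_{d=0}^{\lambda-1}\Psi_d=O(n\lambda^5/\eps)$.
\end{proof}

\subsection{Computing Blocker Sets and Bridges}\label{sec:blocker}

\begin{definition}[{\bf Blocker Set}, after~\cite{King99,ARKP18}]
A vertex set $Q$ \emph{$g$-blocks} a walk if any $g$ consecutive vertices of the walk include a vertex of $Q$.
\end{definition}

As in~\cite{AR18}, we handle pieces of $g$ hops by searching with $2g$ hops.

\begin{proof}[Proof of Lemma~\ref{lem:bridge}]
Let $\ell=\lceil\log_2(3n/\eps)\rceil$ and $\delta=\eps/(4(\ell+1)^2)$. We will change the given walk in at most $(\ell+1)^2$ rounds. Each round $(1+\delta)^2$-replaces some edge-disjoint subwalks. The cost therefore grows by a factor of at most $e^{\eps/2}\le1+\eps$. In particular it stays at most $3$, so the walk always has at most $2^\ell$ edges. The \emph{thresholds} are the $\Ot(1/\eps)$ numbers $(1+\delta)^i\eps/n$, $i\ge0$, up to the first that exceeds $3$.

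\smallskip\noindent\emph{The blocker sets.}
We build sets $Q_g$ of size $\Ot(n_H/g)$ for $g=1,3,9,\dots$, stopping at the first $g\ge h$. The set $Q_1$ contains all vertices. Given $Q_g$, apply Lemma~\ref{lem:dp} from each vertex of $Q_g$, for each threshold $b$, with unit periods and period bound $2g$. Write out the walks found and remove their loops. These, and the one-vertex paths, are the \emph{stored paths} of stage $g$. Every walk from $Q_g$ with at most $2g$ edges and cost at most $3$ is $(1+\delta)^2$-replaced by a stored path.

Cut each stored path into consecutive groups of $\lceil g/2\rceil$ vertices, ignoring an incomplete last group. Let $Q_{3g}$ be a greedy hitting set for the groups. Each greedy choice hits at least a $g/(2n_H)$ fraction of the remaining groups, so $|Q_{3g}|=\Ot(n_H/g)$. Any $g$ consecutive vertices of a stored path contain a whole group, so $Q_{3g}$ $g$-blocks every stored path. A stage takes $\Ot(|Q_g|\,g\,m_H/\eps^2)=\Ot(n_Hm_H/\eps^2)$ time.

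Every walk is $1$-blocked by $Q_1$. We show that $\ell+1$ rounds turn a walk that is $g$-blocked by $Q_g$ into one that is $3g$-blocked by $Q_{3g}$. If the walk visits $Q_g$ at most once, it has fewer than $2g$ vertices and there is nothing to do. Otherwise cut it at these visits into a head, a tail, and middle pieces of at most $g$ edges. In one round, replace each middle piece by a stored path.

Call a middle piece \emph{free} if it avoids $Q_{3g}$; it then has fewer than $g$ vertices. In each further round, pair up neighbours within every maximal run of free pieces. A pair starts in $Q_g$ and has fewer than $2g$ edges, so we can replace it by one stored path. A run of length $r$ leaves runs of length at most $\lceil r/2\rceil$, so after $\ell$ rounds no two free pieces are adjacent. A stretch that avoids $Q_{3g}$ now consists of at most one free piece and at most two other parts. Each such part lies in the head, the tail or a single piece, and adds fewer than $g$ vertices. So the stretch has fewer than $3g$ vertices.

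\smallskip\noindent\emph{The bridges.}
Let $g<3h$ be the last stage and $Q=Q_g$. Start with the stored paths between vertices of $Q$. Repeat the following $\ell$ times. Form all concatenations of two current walks, counting one-vertex walks as current. Then, for each pair of distinct ends and each threshold, keep the lightest walk whose cost is within the threshold. The final walks are the bridges. Their number and the time are as stated.

After at most $\ell(\ell+1)$ rounds our walk is $g$-blocked by $Q$. If it visits $Q$ at most once, it has $O(h)$ edges. Otherwise the part between its first and last visits consists of at most $2^\ell$ pieces of at most $g$ edges. One round replaces them by stored paths, and $\ell$ rounds of pairing reduce them to at most one bridge. The head and tail have $O(h)$ edges.
\end{proof}

\section{A Near-Linear Time Algorithm for Integer Weights}\label{sec:int}

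The classical dynamic program keeps $n/\eps$ labels at each vertex, because rounding errors add up over $n$ edges. Random rounding would let the errors cancel on a fixed path. But a search run after the coins are tossed could pick a path on which they do not cancel.

We therefore toss no coins, and take the expectation inside the recurrence. An edge is then chosen before its rounding is known. As in Section~\ref{sec:real} we compute with a budget larger than the one we must match. The spare budget makes the error in weight exponentially small, and integrality removes it.

If $L>n$, Theorem~\ref{thm:int} follows from Lemma~\ref{lem:dp} with unit periods and $\Lambda=n$. So let $L\le n$, and put
\[ K=\Big\lceil\min\big\{80L/\eps^2,\ 8\sqrt{nL}/\eps\big\}\Big\rceil,\qquad D=\eps K/2,\qquad J=\lfloor K+D\rfloor,\qquad M=4n^2W. \]
Let $\nu=\min\{n,5K\}$ and $\eta=\min\{1/2,D/(2\nu)\}$. We have $K\ge8L/\eps$ and $\eps^2K^2\ge16\nu L$, whichever term defines $K$. Hence
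\begin{equation}\label{eq:tail}
\eta D-\eta^2\nu\ \ge\ \eta D/2\ =\ \min\{D/4,\ D^2/(4\nu)\}\ \ge\ L.
\end{equation}

For each edge write $Kc(e)=a_e+p_e$, with $a_e$ an integer and $0\le p_e<1$. We compute an integer label $x(v,j)$ for each vertex $v$ and each \emph{level} $j=0,\dots,J$. For $j<0$ put $x(v,j)=M$ for every $v$, including $s$. The \emph{offer} of $e=(u,v)$ at level $j$ is
\[ 4n\,w(e)+\big\lceil(1-p_e)\,x(u,j-a_e)+p_e\,x(u,j-a_e-1)\big\rceil. \]
To \emph{relax} $e$, compare the offer with $x(v,j)$. If it is smaller, store it in $x(v,j)$ and record $e$ as the parent of $(v,j)$.

\begin{algorithm}[ht]
\caption{Level $j$ of the algorithm for integer weights (run for $j=0,\dots,J$)}\label{alg:int}
\begin{algorithmic}[1]
\State $x(s,j)\gets0$, and $x(v,j)\gets x(v,j-1)$ for all $v\ne s$.
\State Relax every edge with $a_e\ge1$.
\State Put all vertices in a priority queue keyed by $x(\cdot,j)$.
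\State {\bf while} the queue is non-empty: extract a minimum $u$ and relax its outgoing edges with $a_e=0$.
\end{algorithmic}
\end{algorithm}

The output is
\[ \hat d(t)=\Big\lfloor\frac{x(t,J)+n}{4n}\Big\rfloor\ \text{ if }x(t,J)+n<M,\qquad\hat d(t)=\infty\ \text{ otherwise.} \]

Since $x(u,j-1)\ge x(u,j)$, every offer made when $u$ is extracted is at least $x(u,j)$. So vertices are extracted in non-decreasing order of label, and no label changes after extraction. Consequently $x(v,j)$ is at most the offer of every edge into $v$, evaluated at the final labels. If $(v,j)$ has a parent, its label equals the parent's offer, and that offer uses only labels that became final earlier. If it has no parent and $v\ne s$, then $x(v,j)=x(v,j-1)$.

\begin{lemma}\label{lem:upper}
$\hat d(t)\le d(t,1)$ for every $t$.
\end{lemma}
\begin{proof}
Let $P=(v_0,\dots,v_r)$ be an $s$--$t$ path of cost at most $1$. For its edges take independent bits $b_e$ with $\Pr[b_e=1]=p_e$. Let $S_i$ be the sum of $a_e+b_e$ over the first $i$ edges. We claim that for all $j\le J$,
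\[ x(v_i,j)\le4n\,w(v_0,\dots,v_i)+i+M\cdot\Pr[S_i>j]. \]
This is clear if $j<0$ or $i=0$. Otherwise bound $x(v_i,j)$ by the offer of the $i$-th edge, and apply the claim for $i-1$ to the two labels in it. The ceiling adds at most $1$.

We have $\mathrm E[S_r]\le K$ and $\sum_{e\in P}p_e\le\nu$. From $e^y\le1+y+y^2$ for $|y|\le1$ we get $\mathrm E[e^{\eta(b_e-p_e)}]\le e^{\eta^2p_e}$. Since $S_r$ is an integer, Markov's inequality and~\eqref{eq:tail} give
\[ \Pr[S_r>J]=\Pr[S_r>K+D]\le e^{-\eta D+\eta^2\nu}\le e^{-L}\le n/M. \]
Hence $x(t,J)+n\le4n\,w(P)+3n$. This is less than $M$, because $w(P)\le nW-1$. As $w(P)$ is an integer, $\hat d(t)\le w(P)$.
\end{proof}

\begin{lemma}\label{lem:lower}
If $\hat d(t)<\infty$, then in $O(nK)$ time we can find an $s$--$t$ path of weight at most $\hat d(t)$ and cost at most $1+\eps$.
\end{lemma}
\begin{proof}
We walk backward from the state $(t,J)$ until we reach $s$. A traversed edge is \emph{fresh} if it takes us to a vertex not visited before. Let $F$ be the set of fresh edges so far, and $\omega$ the total weight traversed so far. We keep a number $Z>0$, initially $1$. At state $(v,j)$ the potential is
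\[ \Phi=4n\,\omega+x(v,j)+nZ. \]
Initially $\Phi=x(t,J)+n<M$. We never let $\Phi$ increase, so the level never becomes negative.

At a state $(v,j)$ with $v\ne s$ and no parent, move to $(v,j-1)$. This leaves $\Phi$ unchanged. If the parent is $e=(u,v)$, choose a bit $b$ and traverse $e$ to the state $(u,j-a_e-b)$. If $e$ is fresh, also multiply $Z$ by $1+\eta(p_e-b)$.

Average the new value of $\Phi$ over $b=0,1$ with weights $1-p_e$ and $p_e$. The average of $Z$ is unchanged. The average of $4n\,w(e)+x(u,j-a_e-b)$ is at most the offer of $e$, which is $x(v,j)$. So one of the two choices does not increase $\Phi$, and we take it. Each move goes to a state whose label became final earlier, so we reach $s$ within $n(J+1)$ moves.

We claim that $c(F)\le1+\eps$ throughout. Suppose not, and consider the first moment at which $c(F)>1+\eps$. Then $c(F)\le3$. For $e\in F$ let $b_e$ be the bit chosen when $e$ was fresh. The level is non-negative, so $\sum_{e\in F}(a_e+b_e)\le J$. Therefore
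\[ \sum_{e\in F}(p_e-b_e)\ge Kc(F)-J>D,\qquad
\sum_{e\in F}(p_e-b_e)^2\le\min\Big\{|F|,\sum_{e\in F}(p_e+b_e)\Big\}\le\nu, \]
where the last step uses $|F|<n$ and $3K+J\le5K$. Since $\ln(1+y)\ge y-y^2$ for $|y|\le1/2$, inequality~\eqref{eq:tail} gives $Z\ge e^L\ge8nW$. Then $\Phi\ge2M$, a contradiction.

At the end $4n\,\omega\le x(t,J)+n$. As $\omega$ is an integer, $\omega\le\hat d(t)$. The fresh edges form a tree directed toward $t$ that contains $s$. Its $s$--$t$ path has weight at most $\omega$ and cost at most $c(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Correctness is Lemmas~\ref{lem:upper} and~\ref{lem:lower}. There are $O(K)$ levels, and each takes $O(m+n\log n)$ time with a Fibonacci heap.
\end{proof}

Words of $O(\log(nW/\eps))$ bits suffice. Take $\eps$ to be a power of two and first round costs down to multiples of $\eps/n$, which adds at most $\eps$ to the cost guarantee. Labels are integers in $[0,M]$. The number $Z$ can be kept in floating point and rounded down with relative error at most $1/(2n)$ at each of its fewer than $n$ updates. This only lowers $\Phi$ and loses a factor of at most $2$ in $Z$, so the contradiction above still holds.

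\section{Additional Results}\label{sec:add}

\subsection{An FPTAS that Respects the Budget}

We exchange the two criteria and search for the optimum, as in~\cite{Has92,LR01}.

\begin{proof}[Proof of Theorem~\ref{thm:fptas}]
Delete the edges of cost above $C$, and let $d^*=d(t,C)$. By binary search, with $O(\log n)$ runs of Dijkstra's algorithm, find the least $\theta\ge0$ such that the edges of weight at most $\theta$ contain an $s$--$t$ path of cost at most $C$. Then $\theta\le d^*\le n\theta$. If $\theta=0$ we are done.

To \emph{test} a value $X>0$, solve one-sided RSP with $c$ as the weight, $w$ as the cost and $X$ as the budget. The test succeeds if it returns a path $P$ with $c(P)\le C$; this path has $w(P)\le(1+\eps)X$. There is no error in $c$, so the test succeeds whenever $X\ge d^*$.

Let $X_i=(1+\eps)^i\theta$. Binary search with $\Ot(1)$ tests finds $i\ge0$ such that $X_i$ succeeds and either $i=0$ or $X_{i-1}$ fails. In both cases $X_i\le(1+\eps)d^*$. The path found has cost at most $C$ and weight at most $(1+\eps)^2d^*$. Rescale $\eps$, and run the tests with Theorem~\ref{thm:int} for (i) and with Theorem~\ref{thm:real} for (ii).
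\end{proof}

\subsection{Hop-Bounded Shortest Paths}

Bellman--Ford computes lightest paths with at most $h$ edges in $O(mh)$ time. Kociumaka and Polak~\cite{KP23} showed that this is optimal, up to subpolynomial factors, under the min-plus convolution hypothesis. Mao~\cite{Mao24} avoids the factor $h$ for those targets whose best $h$-hop path is also a best $2h$-hop path. Taking unit costs and $C=h$ in our theorems shows that a little slack in the hop bound avoids it for all targets.

\begin{corollary}
For any $h$, and any target reachable from $s$ in at most $h$ hops, we can find a path with at most $(1+\eps)h$ edges that is no heavier than the best path with at most $h$ edges. This takes $O((m+n\log n)\,\eps^{-2}\log(nW))$ time for integer weights in $[0,W]$, and the time of Theorem~\ref{thm:real} for non-negative real weights.
\end{corollary}

\section{Conclusion}\label{sec:concl}

Error in both criteria is not needed to approximate restricted shortest paths quickly. For fixed $\eps$, either criterion can be kept exact in deterministic near-linear time when it is integral. For arbitrary real inputs, exchanges that spend only budget, together with blocker sets, give a polynomial improvement over $mn$ at every density.

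Two questions remain. We do not obtain near-linear time for real weights on sparse graphs. We also do not know whether $\Ot(m/\eps)$ time is possible for polynomially bounded integer weights.

\begin{thebibliography}{99}
\bibitem{AR18} U.~Agarwal and V.~Ramachandran. New and simplified distributed algorithms for weighted all pairs shortest paths. arXiv preprint, October 2018.
\bibitem{ARKP18} U.~Agarwal, V.~Ramachandran, V.~King, and M.~Pontecorvi. A deterministic distributed algorithm for exact weighted all-pairs shortest paths in $\tilde O(n^{3/2})$ rounds. In \emph{Proc. PODC}, 2018.
\bibitem{Ash26} V.~Ashvinkumar. A deterministic near-linear time approximation algorithm for restricted shortest paths in directed graphs. arXiv:2610.18337, 2026.
\bibitem{ABK25} V.~Ashvinkumar, A.~Bernstein, and A.~Karczmarz. Faster approximation algorithms for restricted shortest paths in directed graphs. In \emph{Proc. SODA}, 2025. arXiv:2410.17179.
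\bibitem{Ber12} A.~Bernstein. Near linear time $(1+\eps)$-approximation for restricted shortest paths in undirected graphs. In \emph{Proc. SODA}, 2012.
\bibitem{Chan18} T.~M. Chan. Approximation schemes for 0-1 knapsack. In \emph{Proc. SOSA}, 2018.
\bibitem{GJ79} M.~R. Garey and D.~S. Johnson. \emph{Computers and Intractability}. Freeman, 1979.
\bibitem{GRKL01} A.~Goel, K.~G. Ramakrishnan, D.~Kataria, and D.~Logothetis. Efficient computation of delay-sensitive routes from one source to all destinations. In \emph{Proc. INFOCOM}, 2001.
\bibitem{GK25} A.~G\'orkiewicz and A.~Karczmarz. On incremental approximate shortest paths in directed graphs. In \emph{Proc. ICALP}, 2025. arXiv:2502.10348.
\bibitem{HJS25} B.~Haeupler, Y.~Jiang, and T.~Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. arXiv preprint, 2025.
\bibitem{Has92} R.~Hassin. Approximation schemes for the restricted shortest path problem. \emph{Math. Oper. Res.}, 17(1), 1992.
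\bibitem{KS21} A.~Karczmarz and P.~Sankowski. A deterministic parallel APSP algorithm and its applications. In \emph{Proc. SODA}, 2021.
\bibitem{King99} V.~King. Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs. In \emph{Proc. FOCS}, 1999.
\bibitem{Knu77} D.~E. Knuth. A generalization of Dijkstra's algorithm. \emph{Inform. Process. Lett.}, 6(1), 1977.
\bibitem{KP23} T.~Kociumaka and A.~Polak. Bellman--Ford is optimal for shortest hop-bounded paths. In \emph{Proc. ESA}, 2023.
\bibitem{KD01} H.~J. Kushner and P.~Dupuis. \emph{Numerical Methods for Stochastic Control Problems in Continuous Time}. Springer, 2nd edition, 2001.
\bibitem{Li25} J.~Li. Deterministic padded decompositions and negative-weight shortest paths. arXiv preprint, 2025.
\bibitem{LR01} D.~H. Lorenz and D.~Raz. A simple efficient approximation scheme for the restricted shortest path problem. \emph{Oper. Res. Lett.}, 28(5), 2001.
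\bibitem{Mao24} X.~Mao. Fully dynamic all-pairs shortest paths: Likely optimal worst-case update time. In \emph{Proc. STOC}, 2024. arXiv:2306.02662.
\bibitem{Rag88} P.~Raghavan. Probabilistic construction of deterministic algorithms: Approximating packing integer programs. \emph{J. Comput. Syst. Sci.}, 37(2), 1988.
\bibitem{War87} A.~Warburton. Approximation of Pareto optima in multiple-objective, shortest-path problems. \emph{Oper. Res.}, 35(1), 1987.
\end{thebibliography}

\end{document}
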